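\documentclass[12pt,oneside,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}^2}
\newcommand{\eps}{\varepsilon}
\newcommand{\jap}[1]{\langle #1\rangle}
\newcommand{\T}{\mathcal{T}}
\newcommand{\fin}{f_{\mathrm{in}}}
\newcommand{\Tb}{T_{\mathrm{Boot}}}
\newcommand{\Riem}{\mathrm{Riem}}
\newcommand{\Ric}{\mathrm{Ric}}

\begin{document}
\title[Stability of Minkowski space for Einstein--Boltzmann]
{Stability of Minkowski space for the spherically symmetric
Einstein--Boltzmann system}
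\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the Einstein--Boltzmann system for massive particles in spherical
symmetry, with hard or soft cut-off cross sections, hard balls included. We
prove that smooth asymptotically flat data which are small in a weighted
$L^\infty$ norm launch a unique global solution, and that the spacetime is
future causally geodesically complete. The energy density and the curvature
decay at the sharp rate $t^{-3}$, and the whole ADM mass is carried away by
asymptotically free particles. This is the collisional counterpart of the 1992
theorem of Rein and Rendall.

The proof transfers to curved spacetime the method by which Chaturvedi proved
stability of vacuum for the Landau equation with hard potentials. That method
couples Luk's null structure with a decreasing exponential weight and a
hierarchy of velocity weights. We replace the weight $x-(t+1)v$ by the initial
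position of the geodesic, and show that the null structure survives uniformly up
to the speed of light.
\end{abstract}
\maketitle

\section{Introduction}

We study a self-gravitating gas of colliding particles of rest mass one. The
spacetime is $[0,\infty)\times\R^3$ with a spherically symmetric metric in
Schwarzschild coordinates,
\[
\mathbf g=-e^{2\mu(t,r)}dt^2+e^{2\lambda(t,r)}dr^2+r^2d\Omega^2,\qquad
r=|x|,\qquad \lambda(t,0)=\mu(t,\infty)=0 .
\]
Greek indices run over $0,\dots,3$, the indices $i,k,l$ run over $1,2,3$, and
repeated indices are summed. We use the orthonormal frame
\[
e_0=e^{-\mu}\partial_t,\qquad e_i=\partial_{x_i}-h\,x_ix_k\partial_{x_k},\qquad
h:=\frac{1-e^{-\lambda}}{r^2},
\]
and write $\nabla_{e_\alpha}e_\beta=\Gamma^\gamma_{\alpha\beta}e_\gamma$. A
particle has four-momentum $v^\alpha e_\alpha$, where $v\in\R^3$ and
$v^0=\jap v:=\sqrt{1+|v|^2}$. Its velocity is $\hat v=v/\jap v$. The particle
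density $f(t,x,v)\ge0$ is spherically symmetric, that is, $f(t,Ox,Ov)=f(t,x,v)$
for $O\in SO(3)$. With
$H_\alpha:=e_\alpha-\Gamma^i_{\alpha\beta}v^\beta\partial_{v_i}$, the
Einstein--Boltzmann system reads
\begin{equation}\label{e.EB}
v^\alpha H_\alpha f=\jap v\,Q(f,f),\qquad
\Ric^{\alpha\beta}-\tfrac12\,\mathrm{Scal}\;\mathbf g^{\alpha\beta}
=8\pi\int v^\alpha v^\beta f\,\frac{dv}{\jap v}.
\end{equation}

Here $Q(f_1,f_2)=Q^+(f_1,f_2)-f_1\,\nu[f_2]$ is the collision operator of
special relativity \cite{CK}:
\begin{gather*}
Q^+(f_1,f_2)(v)=\int_{\R^3}\!\int_{\Sph}K f_1(v')f_2(v_*')\,d\omega\,dv_*,\qquad
\nu[f_2](v)=\int_{\R^3}\!\int_{\Sph}K f_2(v_*)\,d\omega\,dv_*,\\
K=\frac{g\sqrt{g^2+4}}{\jap v\jap{v_*}}\,\sigma(g,\theta),\qquad
g=g(v,v_*)=\sqrt{|v-v_*|^2-(\jap v-\jap{v_*})^2}.
\end{gather*}
In the center of momentum frame of $v$ and $v_*$, the four-momenta of $v'$ and
$v_*'$ are $\frac12(\sqrt{g^2+4},\pm g\omega)$, and $\theta$ is the scattering
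angle. We only assume that the cross section $\sigma$ is measurable and that
\begin{equation}\label{e.sigma}
0\le\sigma(g,\theta)\le\sigma_0\,(g^2+g^{-b})\qquad
\text{for some }\sigma_0>0,\ b\in[0,3).
\end{equation}
This covers hard balls (constant $\sigma$), the hard potentials $g^a$ with
$0\le a\le2$, and the soft potentials $g^{-b}$.

We will work with a reduced form of \eqref{e.EB}, which is equivalent to it by
Lemma~\ref{l.equiv}. Set
\[
\rho=\int\jap v f\,dv,\quad \mathbf j=\int vf\,dv,\quad
S=\int v\otimes\hat v\,f\,dv,\quad m=\int_{|y|\le r}\rho(t,y)\,dy,\quad
\bar m=\frac m{r^3}.
\]
The reduced system is
\begin{gather}
\T f:=\partial_tf+U\cdot\nabla_xf+\jap v\,F\cdot\nabla_vf=e^\mu Q(f,f),
\label{e.kin}\\
e^{-2\lambda}=1-2r^2\bar m,\qquad
\nabla_x\mu=e^{2\lambda}(\bar mx+4\pi Sx),\label{e.field}
\end{gather}
where
\begin{equation}\label{e.UF}
\begin{aligned}
U&=e^\mu\big(\hat v-h(x\cdot\hat v)x\big),\\
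F&=e^{\mu+\lambda}\big(4\pi(\mathbf j\cdot\hat v)x-4\pi Sx-\bar mx\big)
+e^\mu h\big((x\cdot\hat v)\hat v-|\hat v|^2x\big).
\end{aligned}
\end{equation}

The vacuum $f=0$ is Minkowski space. Our main theorem says that it is globally
stable.

\begin{theorem}\label{t.global}
Let $N>3$ and $d_0>0$, and assume \eqref{e.sigma}. There is
$\eps_0=\eps_0(N,d_0,\sigma_0,b)>0$ with the following property. Let $\fin\ge0$
be smooth and spherically symmetric, and suppose that
\begin{equation}\label{e.data}
\sup_{x,v}\ \jap x^N\jap v^{4N}e^{2d_0\jap v}\,|\fin(x,v)|\le\eps
\end{equation}
for some $\eps\in(0,\eps_0]$. Suppose also that the same supremum is finite for
every derivative of $\fin$. Then \eqref{e.EB} has a unique regular solution on
$[0,\infty)$ with $f(0)=\fin$. Moreover:
\begin{enumerate}
\item[(i)] In the frame $(e_\alpha)$,
\[
|\lambda|+|\mu|\lesssim\frac{\eps}{1+t+r},\qquad
|\Gamma|\lesssim\frac{\eps}{(1+t+r)^2},\qquad
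\rho+|\Riem|\lesssim\frac{\eps}{(1+t+r)^3}.
\]
\item[(ii)] Every future directed causal geodesic is future complete.
\item[(iii)] Let $(X(t),V(t))$ be the position and momentum along the geodesic
which starts from $(x,v)$ at $t=0$. The limits
$V_\infty(x,v)=\lim_{t\to\infty}V(t)$ and
$f_\infty(x,v)=\lim_{t\to\infty}f(t,X(t),V(t))$ exist. Uniformly in $\xi\ge0$,
\[
\lim_{t\to\infty}m(t,t\xi)=m_\infty(\xi):=
\iint_{\{|\hat V_\infty|\le\xi\}}\jap{V_\infty}f_\infty\,
e^{\lambda(0,x)}\,dx\,dv,
\]
and $m_\infty(1)$ is the ADM mass.
\end{enumerate}
\end{theorem}
Regular solutions are defined in Section~\ref{s.notation}. In particular they
are smooth and non-negative.

\begin{remark}
The derivatives of $\fin$ need not be small, and $\sigma$ need not be
continuous. The condition $N>3$ is the one under which \eqref{e.data} implies
finite mass. By (iii), the rate $t^{-3}$ for $\sup_x\rho$ is sharp unless
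$\fin=0$. The condition $b<3$ corresponds to the non-relativistic exponent
$\gamma=1-b>-2$, which is also the threshold in \cite{Luk}.
\end{remark}

\begin{remark}
The ADM mass may be arbitrarily large. Indeed, if $f$ solves the system with
cross section $\sigma$, then $R_0^2f(R_0t,R_0x,v)$ solves it with cross section
$\sigma/R_0$. So for $\fin$ as in the theorem and any $R_0\ge1$, the data
$R_0^{-2}\fin(x/R_0,v)$ also launch a future complete solution. Their mass is
$R_0$ times that of $\fin$.
\end{remark}

To our knowledge, Theorem~\ref{t.global} is the first global existence theorem
for the Cauchy problem for the Einstein--Boltzmann system beyond spatially
homogeneous spacetimes. We do not treat the problem without symmetry, nor cross
sections without angular cut-off.

\subsection{Related works}
\begin{enumerate}
\item \textbf{The Einstein--Boltzmann system.} Local existence goes back to
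Bancel and Choquet-Bruhat \cite{BCB}, under a regularity hypothesis on the
collision operator. Lee and Rendall \cite{LR} examine this hypothesis and the
positivity of solutions. Global results are known in homogeneous cosmology; see
for instance \cite{NT,LN} and the survey \cite{And}.

\item \textbf{Collisionless matter.} For $Q=0$, the closest result is the
theorem of Rein and Rendall \cite{RR} on small, compactly supported,
spherically symmetric data. The symmetry assumption was removed by Lindblad and
Taylor \cite{LT} and by Fajman, Joudioux and Smulevici \cite{FJS}. The proof in
\cite{RR} uses that $f$ is constant along geodesics and that the momenta stay
bounded. Collisions destroy both properties.

\item \textbf{The Boltzmann equation near vacuum.} The non-relativistic theory
in weighted $L^\infty$ spaces starts with Illner and Shinbrot \cite{IS} and
Bellomo and Toscani \cite{BT}. On Minkowski space, Glassey \cite{Gl} and Strain
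\cite{St} constructed global solutions for restricted classes of cross sections.
Recently Cao and Li \cite{CL} proved stability of vacuum for the relativistic
Vlasov--Maxwell--Boltzmann system, and Hu, Liu, Peng and Zhou \cite{HLPZ}
studied near-vacuum solutions of low regularity. Takou and Ciake Ciake \cite{TC}
considered a given spherically symmetric gravitational field. In all these works
the metric is prescribed.

\item \textbf{The Landau equation near vacuum.} Luk \cite{Luk} proved stability
of vacuum for moderately soft potentials and found the null structure recalled
below. Chaturvedi \cite{Cha} treated hard potentials, where the collision
operator loses velocity moments. He combined the null structure with a weight
$e^{d(t)\jap v}$ and a hierarchy of polynomial weights, and that combination is
our starting point. A decreasing Gaussian weight had been used for the local
theory in \cite{HST}. For very soft potentials the collisions are no longer
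perturbative; see \cite{ChL,Li}.
\end{enumerate}

\subsection{Proof strategy}
We prove local existence and then bootstrap the decay of $\rho$.
\begin{enumerate}
\item \textbf{Null structure on a curved spacetime.} In \cite{Luk,Cha} the decay
comes from the inequality
\[
(1+t)|v-v_*|\le|x-(t+1)v|+|x-(t+1)v_*|.
\]
Gravity has long range, so $x-t\hat v$ grows logarithmically along geodesics,
and this loss would feed back into $\rho$. We use instead the position
$Z(t,x,v)$ at time $0$ of the geodesic through $(t,x,v)$. It is exactly
conserved, and we prove that
\begin{equation}\label{e.null}
(1+t)|\hat v-\hat v_*|\le3\big(\jap{Z(v)}+\jap{Z(v_*)}\big).
\end{equation}
Estimating $\partial Z/\partial v$ is the method of Bardos and Degond \cite{BD},
and doing so with the Jacobi equation is an idea of \cite{RR}. We need the
estimate uniformly in $v\in\R^3$. We obtain this by taking $\hat v$ as the
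variable and reading the Jacobi equation modulo the tangent of the geodesic.

\item \textbf{Passing the weight through a collision.} In the non-relativistic
case $|x-tv|^2$ is a collision invariant. Here $|Z|^2$ is not, and comparing
$Z(v)$ with $Z(v')$ and $Z(v_*')$ costs powers of the energies. We show that the
cost falls only on $v_*$ and on the less energetic of $v',v_*'$, where it is
affordable. A second use of \eqref{e.null} shows that $\jap{v'}\jap{Z(v')}$ is
large except on a small set of scattering directions. This gives the integrable
decay $(1+t)^{-1-\delta}$ for the gain term.

\item \textbf{Moment loss.} Hard potentials lose powers of $\jap v$, and so does
the gravitational force when it acts on an exponential weight. As in \cite{Cha},
we take $d(t)=d_0(1+(1+t)^{-\delta})$. The weight $e^{d(t)\jap v}$ then produces
a damping term of size $(1+t)^{-1-\delta}\jap v$, which absorbs both losses.
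Also as in \cite{Cha}, higher derivatives carry fewer powers of $\jap v$.

\item \textbf{Continuation.} Differentiating \eqref{e.kin} in $x$ gives a term
quadratic in $\nabla f$. We differentiate with the fields $H_i$ and the Lorentz
boosts instead. They obey a Leibniz rule with the collision operator; a rule of
this kind is also used in \cite{CL}. Their commutators contain derivatives of
$\Gamma$ only through the curvature, which in spherical symmetry is bounded by
undifferentiated moments of $f$. The first order estimate is therefore linear.
\end{enumerate}

\subsection{Paper organization}
Section~\ref{s.notation} fixes the notation. Section~\ref{s.collision} contains
the estimates for $Q$, which do not involve the metric. Local existence is
proved in Section~\ref{s.local}. The bootstrap theorem is stated in
Section~\ref{s.boot} and proved in Sections~\ref{s.coef} and~\ref{s.weighted}.
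Section~\ref{s.proof} completes the proof of Theorem~\ref{t.global}.

\section{Notations and spaces}\label{s.notation}

\textbf{Constants.} We write $A\lesssim B$ if $A\le CB$, where $C$ depends only
on $N,d_0,\sigma_0,b$ and on the integers $n,n_1,n_2$ when these appear. We set
\[
\tau=1+t,\qquad \delta=\min\Big\{\frac12,\frac{3-b}2\Big\},\qquad
d(t)=d_0(1+\tau^{-\delta}).
\]
Thus $d_0\le d\le2d_0$ and $\dot d=-\delta d_0\tau^{-1-\delta}$.

\textbf{Geometry.} Let $\mathbf n=x/r$. By symmetry, $\mathbf j=j\mathbf n$ and
$S=p\,\mathbf n\otimes\mathbf n+p_T(I-\mathbf n\otimes\mathbf n)$, with
$|j|\le\rho$ and $0\le p,p_T\le\rho$. Subscripts $t$ and $r$ denote partial
derivatives. The non-zero connection coefficients are
\begin{equation}\label{e.Gamma}
\Gamma^i_{00}=\Gamma^0_{0i}=e^{-\lambda}\mu_r\mathbf n_i,\qquad
\Gamma^k_{i0}=\Gamma^0_{ik}=e^{-\mu}\lambda_t\mathbf n_i\mathbf n_k,\qquad
\Gamma^l_{ik}=h(x_l\delta_{ik}-x_k\delta_{il}).
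\end{equation}
The Einstein equations consist of \eqref{e.field} and (see \cite{RR,And})
\begin{gather}
\lambda_t=-4\pi re^{\lambda+\mu}j,\label{e.E3}\\
e^{-2\lambda}\big(\mu_{rr}+(\mu_r-\lambda_r)(\mu_r+r^{-1})\big)
-e^{-2\mu}\big(\lambda_{tt}+\lambda_t(\lambda_t-\mu_t)\big)=8\pi p_T.\label{e.E4}
\end{gather}

\textbf{Vector fields.} The boosts are $B_i=\jap v\partial_{v_i}$. A
\emph{Lorentz generator} is a linear combination, with coefficients independent
of $v$, of the $B_i$ and of the rotations $\hat v_iB_k-\hat v_kB_i=[B_i,B_k]$.
Note that $B_i\hat v_k=\delta_{ik}-\hat v_i\hat v_k$. We write $D^I$ for a
product of $|I|$ fields taken from $\{\partial_{x_i},B_i\}$.

\textbf{Norms.} For a function of $(x,v)$ considered at time $t$, we put
\[
W_0=\jap x^N\jap v^{4N}e^{d(t)\jap v},\qquad
\|f\|_n=\max_{|I|\le n}\ \sup_{x,v}\frac{W_0|D^If|}{\jap v^{|I|}},\qquad
\|f\|_*=\sup_{x,v}\frac{W_0|f|}{\jap v}.
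\]

\textbf{Regular solutions.} A solution on a time interval is \emph{regular} if
it is smooth and spherically symmetric, $f\ge0$, and on every compact
subinterval $\sup 2m/r<1$ and each norm $\|f(t)\|_n$ is bounded.

\section{Estimates for the collision operator}\label{s.collision}

The quantity $g(v,v_*)$ is the Minkowski length of the difference of the two
four-momenta. Hence $g(v',v_*')=g$. Likewise, if $v_1',v_2'$ are the values of
$v'$ for two directions $\omega_1,\omega_2$, then
\begin{equation}\label{e.sphere}
g(v_1',v_2')=\tfrac12\,g\,|\omega_1-\omega_2|.
\end{equation}
The same holds for $v_*'$. Since $v_*'=v_*$ for one choice of $\omega$, we have
$g(v_*,v_*')\le g$. The map $\omega\mapsto-\omega$ exchanges $v'$ and $v_*'$.

The inequalities of the first lemma are classical; see \cite{GS}.

\begin{lemma}\label{l.kin}
For all $v,v_*\in\R^3$,
\begin{equation}\label{e.g}
g\le\tfrac12g\sqrt{g^2+4}\le\jap v\jap{v_*}|\hat v-\hat v_*|,\qquad
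\frac{|v-v_*|^2}{\jap v\jap{v_*}}\le g^2\le4\jap v\jap{v_*}.
\end{equation}
If $g\ge1$, then $K\lesssim g^2$. If $g\le1$, then $K\lesssim g^{1-b}$ and
$|v-v_*|\le2\jap{v_*}g$.
\end{lemma}
\begin{proof}
From $g^2=2(\jap v\jap{v_*}-v\cdot v_*-1)$ we compute
\[
\frac{g^2(g^2+4)}{4\jap v^2\jap{v_*}^2}
=|\hat v-\hat v_*|^2-|\hat v\times\hat v_*|^2,\qquad
\frac{g^2}2=\frac{|v-v_*|^2+|v\times v_*|^2}{\jap v\jap{v_*}+1+v\cdot v_*}.
\]
Together with $1+|v||v_*|\le\jap v\jap{v_*}$, this gives \eqref{e.g}. The bounds
on $K$ follow from \eqref{e.sigma} and \eqref{e.g}. If $g\le1$, then
$(\jap v-\jap{v_*})^2\le|v-v_*|^2\le\jap v\jap{v_*}$. So $\jap v\le3\jap{v_*}$,
and the last claim follows from \eqref{e.g}.
\end{proof}

\begin{lemma}\label{l.deflect}
In every collision,
\[
|\hat v-\hat v'|\lesssim\frac{\jap{v_*}\jap{v_*'}^3}{\jap{v'}}\,
|\hat v'-\hat v_*'|.
\]
\end{lemma}
\begin{proof}
We have $\jap{v'}(\hat v'-\hat v)=v'-v+(\jap v-\jap{v'})\hat v$. By conservation
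of momentum, $\jap{v'}|\hat v-\hat v'|\le2|v-v'|=2|v_*-v_*'|$. It remains to
bound $|v_*-v_*'|$.

\emph{Case 1: $\jap{v'}\ge2\jap{v_*'}$.} Then
\[
2|\hat v'-\hat v_*'|\ge|\hat v'|^2-|\hat v_*'|^2
=\jap{v_*'}^{-2}-\jap{v'}^{-2}\ge\tfrac34\jap{v_*'}^{-2},
\]
and the trivial bound $|v_*-v_*'|\le2\jap{v_*}\jap{v_*'}$ suffices.

\emph{Case 2: $\jap{v'}\le2\jap{v_*'}$.} We use $g(v_*,v_*')\le g(v',v_*')$ and
apply \eqref{e.g} to both pairs:
\[
|v_*-v_*'|\le\jap{v_*}^{\frac12}\jap{v_*'}^{\frac12}g(v',v_*')
\le2\jap{v_*}^{\frac12}\jap{v_*'}^{\frac52}|\hat v'-\hat v_*'|.\qedhere
\]
\end{proof}

We now isolate the property of $x-t\hat v$ that we need.

\begin{definition}
Let $t\ge0$. A map $Z:\R^3\to\R^3$ is \emph{$t$-dispersive} if, for all $v,v_*$,
\[
\tfrac12t|\hat v-\hat v_*|\le|Z(v)-Z(v_*)|\le2t|\hat v-\hat v_*|.
\]
\end{definition}
Constant maps are $0$-dispersive. Since $|\hat v-\hat v_*|\le2$, every
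$t$-dispersive map satisfies \eqref{e.null}. Until the end of
Proposition~\ref{p.Q} we fix such a map, and we write $Z,Z',Z_*'$ for its values
at $v,v',v_*'$.

\begin{lemma}\label{l.int}
For every $n\ge0$ and all $v\ne v_*$,
\begin{gather}
\int_{\R^3}\jap{Z(u)}^{-N}\jap u^ne^{-d_0\jap u}\,du\lesssim\tau^{-3},
\label{e.vol}\\
\int_{\Sph}\big(\jap{v'}\jap{Z'}\big)^{-N}d\omega
=\int_{\Sph}\big(\jap{v_*'}\jap{Z_*'}\big)^{-N}d\omega
\lesssim(\tau g)^{-1-\delta}.\label{e.ang}
\end{gather}
\end{lemma}
\begin{proof}
For any function $\phi\ge1$ we have
$\int\phi^{-N}=N\int_1^\infty L^{-N-1}|\{\phi\le L\}|\,dL$.

Since $du=\jap u^5d\hat u$, the integral in \eqref{e.vol} is at most a constant
times $\int_{|\hat u|<1}\jap{Z(u)}^{-N}d\hat u$. By \eqref{e.null}, the set of
$\hat u$ with $\jap{Z(u)}\le L$ has diameter at most $6L/\tau$. Its volume is
thus $O(L^3\tau^{-3})$, and \eqref{e.vol} follows because $N>3$.

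Next let $\omega_1,\omega_2$ lie in
$\Sigma_L=\{\omega:\jap{v'}\jap{Z'}\le L\}$. By \eqref{e.sphere}, \eqref{e.g}
and \eqref{e.null},
\[
\tfrac12g|\omega_1-\omega_2|\le\jap{v_1'}\jap{v_2'}|\hat v_1'-\hat v_2'|
\le\frac3\tau\jap{v_1'}\jap{v_2'}\big(\jap{Z(v_1')}+\jap{Z(v_2')}\big)
\le\frac{6L^2}\tau.
\]
Hence $|\Sigma_L|\lesssim\min\{1,L^2/(\tau g)\}^2\le(L^2/(\tau g))^{1+\delta}$.
Since $2+2\delta\le3<N$, this gives \eqref{e.ang}.
\end{proof}

\begin{lemma}\label{l.weight}
Let $d\ge d_0$ and $W(v)=\jap{Z(v)}^N\jap v^{4N}e^{d\jap v}$. Then
\[
\frac{W(v)}{W(v')W(v_*')}\lesssim\jap{v_*}^Ne^{-d_0\jap{v_*}}
\Big[\big(\jap{v'}\jap{Z'}\big)^{-N}+\big(\jap{v_*'}\jap{Z_*'}\big)^{-N}\Big].
\]
\end{lemma}
\begin{proof}
The claim is symmetric under $\omega\mapsto-\omega$, so we may assume
$\jap{v_*'}\le\jap{v'}$. By conservation of energy, $\jap v\le2\jap{v'}$, and
the exponentials combine to $e^{-d\jap{v_*}}$. Lemma~\ref{l.deflect} and the
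inequality $t|\hat v'-\hat v_*'|\le2(|Z'|+|Z_*'|)$ give
\[
\jap Z\le\jap{Z'}+2t|\hat v-\hat v'|
\lesssim\jap{v_*}\jap{v_*'}^3\Big(\jap{Z'}+\frac{\jap{Z_*'}}{\jap{v'}}\Big).
\]
Therefore
\[
\frac{W(v)}{W(v')W(v_*')}\lesssim\jap{v_*}^Ne^{-d_0\jap{v_*}}
\jap{v_*'}^{3N-4N}\Big(\jap{Z_*'}^{-N}+\jap{v'}^{-N}\jap{Z'}^{-N}\Big).\qedhere
\]
\end{proof}

\begin{proposition}\label{p.Q}
Let $W$ be as in Lemma~\ref{l.weight} and let $n_1,n_2\ge0$. If
$W|f_1|\le\jap v^{n_1}$ and $W|f_2|\le\jap v^{n_2}$, then
\[
W|Q^+(f_1,f_2)|\lesssim\tau^{-1-\delta}\jap v^{n_1+n_2+\frac12},\qquad
|\nu[f_2]|\lesssim\tau^{-1-\delta}\jap v.
\]
The same bounds hold with $W_0$ in place of $W$ and without the factor
$\tau^{-1-\delta}$.
\end{proposition}
\begin{proof}
Put $n=n_1+n_2$. Since $\jap{v'},\jap{v_*'}\le2\jap v\jap{v_*}$,
Lemma~\ref{l.weight} and \eqref{e.ang} give
\[
W|Q^+(f_1,f_2)|\lesssim\tau^{-1-\delta}\jap v^n
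\int\big(\sup_\omega K\big)\,g^{-1-\delta}\jap{v_*}^{N+n}e^{-d_0\jap{v_*}}dv_*.
\]
We now use Lemma~\ref{l.kin}. Where $g\ge1$, we have
$Kg^{-1-\delta}\lesssim g\lesssim\jap v^{1/2}\jap{v_*}^{1/2}$. Where $g\le1$, we
have $Kg^{-1-\delta}\lesssim\jap{v_*}^3|v-v_*|^{-b-\delta}$, and $b+\delta<3$.
So the integral is $O(\jap v^{1/2})$.

For $\nu$, let $b_1=\max\{b-1,0\}$. Lemma~\ref{l.kin} gives
$K\lesssim\jap v\jap{v_*}+\jap{v_*}^2|v-v_*|^{-b_1}$. By \eqref{e.vol}, the
first term contributes $O(\jap v\tau^{-3})$. We integrate the second term
directly over $|v-v_*|\le\tau^{-1}$, and use \eqref{e.vol} on the complement.
Both parts are $O(\tau^{b_1-3})$, and $3-b_1\ge1+\delta$.

The last assertion is the case of the $0$-dispersive map $Z\equiv x$.
\end{proof}

\begin{lemma}\label{l.Leibniz}
Let $f_1,f_2$ be smooth, with all derivatives decaying exponentially in $v$.
Then $Q^+(f_1,f_2)$ and $\nu[f_2]$ are smooth, and for every Lorentz generator
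$Y$,
\[
Y\big(\jap vQ^+(f_1,f_2)\big)=\jap v\big(Q^+(Yf_1,f_2)+Q^+(f_1,Yf_2)\big),\qquad
Y\big(\jap v\nu[f_2]\big)=\jap v\nu[Yf_2].
\]
\end{lemma}
\begin{proof}
Let a proper orthochronous Lorentz transformation $\Lambda$ act on all four
momenta of a collision. It preserves $g$, $\theta$ and $dv_*/\jap{v_*}$, and it
changes $\omega$ by a rotation. Hence
\[
\big(\jap vQ^+(f_1,f_2)\big)\circ\Lambda
=\jap vQ^+(f_1\circ\Lambda,f_2\circ\Lambda),\qquad
\big(\jap v\nu[f_2]\big)\circ\Lambda=\jap v\nu[f_2\circ\Lambda].
\]
On the right sides the kernel does not depend on $\Lambda$. By dominated
convergence they are smooth in $\Lambda$. The group acts transitively on
momenta, so smoothness in $v$ follows. The identities follow by differentiating
at $\Lambda=I$.
\end{proof}

\section{Local existence}\label{s.local}

We first check that the reduced system implies the full one. The argument is
that of \cite{RR} for $Q=0$.

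\begin{lemma}\label{l.equiv}
The regular solutions of \eqref{e.EB} and of \eqref{e.kin}--\eqref{e.field}
coincide. For such a solution the characteristics of $\T$ are the timelike
geodesics, their flow preserves $e^\lambda dx\,dv$, and the ADM mass
$M=m(t,\infty)$ is constant.
\end{lemma}
\begin{proof}
If \eqref{e.field} and \eqref{e.E3} hold, then \eqref{e.Gamma} gives
$\T=e^\mu\jap v^{-1}v^\alpha H_\alpha$. For the equivalence it therefore
suffices to derive \eqref{e.E3} and \eqref{e.E4} from the reduced system.

Let $\chi=-4\pi re^{\lambda+\mu}j$. We can rewrite \eqref{e.UF} as
\begin{multline}\label{e.T}
\T=\partial_t+e^{\mu-\lambda}\hat v\cdot\nabla_x
-\big(\chi\,\mathbf n\cdot v+e^{\mu-\lambda}\mu_r\jap v\big)
\mathbf n\cdot\nabla_v\\
+e^\mu h\,(x\times\hat v)\cdot(x\times\nabla_x+v\times\nabla_v).
\end{multline}
The last term annihilates $f$. We integrate \eqref{e.kin} against $\jap v$ and
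$\mathbf n\cdot v$. These are collision invariants, so
\begin{align*}
\rho_t&=-e^{\mu-\lambda}\big(j_r+\tfrac2rj+2\mu_rj\big)-\chi(\rho+p),\\
j_t&=-e^{\mu-\lambda}\big(p_r+\tfrac2r(p-p_T)+\mu_r(\rho+p)\big)-2\chi j.
\end{align*}
By \eqref{e.field},
\begin{equation}\label{e.radial}
\lambda_r=e^{2\lambda}r(4\pi\rho-\bar m),\qquad
\mu_r=e^{2\lambda}r(4\pi p+\bar m).
\end{equation}
Thus $\chi(\rho+p)=-e^{\mu-\lambda}(\lambda_r+\mu_r)j$, and the first equation
becomes $r^2\rho_t=-(r^2e^{\mu-\lambda}j)_r$. Hence
$m_t=-4\pi r^2e^{\mu-\lambda}j$. This shows that $M$ is constant and that
$\lambda_t=e^{2\lambda}m_t/r=\chi$, which is \eqref{e.E3}.

Now differentiate the formula for $\mu_r$ in $r$, differentiate \eqref{e.E3} in
$t$, and use \eqref{e.radial} and the equation for $j_t$. This gives
\begin{align*}
e^{-2\lambda}\big(\mu_{rr}+(\mu_r-\lambda_r)(\mu_r+r^{-1})\big)
&=4\pi\big(rp_r+2p+r\mu_r(\rho+p)\big),\\
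e^{-2\mu}\big(\lambda_{tt}+\lambda_t(\lambda_t-\mu_t)\big)
&=4\pi\big(rp_r+2p-2p_T+r\mu_r(\rho+p)\big).
\end{align*}
The difference is \eqref{e.E4}. Finally, the divergence of \eqref{e.T} in
$(x,v)$ equals $-\T\lambda$, so $e^\lambda dx\,dv$ is invariant.
\end{proof}

The next lemma is the form in which we use the decreasing weight.

\begin{lemma}\label{l.transport}
Let $\mathcal W>0$ satisfy $\T\log\mathcal W\le C_1-\frac12|\dot d|\jap v$. If
$\T u+cu=G$ with $c\ge0$, then
\[
\T(\mathcal Wu)^2\le2C_1(\mathcal Wu)^2+\frac{(\mathcal WG)^2}{|\dot d|\jap v}.
\]
\end{lemma}
\begin{proof}
We have
$\T(\mathcal Wu)^2\le(2C_1-|\dot d|\jap v)(\mathcal Wu)^2
+2|\mathcal Wu||\mathcal WG|$. Apply Young's inequality.
\end{proof}

A spherically symmetric function $f\ge0$ with $\|f\|_0<\infty$ and
$\sup2m/r<1$ determines $\lambda,\mu,U,F$ through \eqref{e.field} and
\eqref{e.UF}. We say that it satisfies $(A_\vartheta)$ at time $t$ if
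\begin{equation}\tag{$A_\vartheta$}
2m/r\le\vartheta\qquad\text{and}\qquad d(t)|F|\le\vartheta|\dot d(t)|.
\end{equation}
Since $\mu\le0\le\lambda$, we always have $|U|\le1$. Also
$|\T\jap v|\le|F|\jap v$. So under $(A_{1/2})$, Lemma~\ref{l.transport} applies
to $\mathcal W=\jap v^{-n}W_0$ for every $n\ge0$, with $C_1\lesssim1$.

\begin{theorem}\label{t.local}
For all $T_1,A>0$ there is $T_{\mathrm{loc}}>0$ such that the following holds.
Let $t_0\in[0,T_1]$, and let $\phi\ge0$ be smooth and spherically symmetric.
Suppose that at time $t_0$ it satisfies $(A_{1/4})$, $\|\phi\|_1\le A$, and
$\|\phi\|_n<\infty$ for all $n$. Then there is a regular solution on
$[t_0,t_0+T_{\mathrm{loc}}]$ with $f(t_0)=\phi$. Any two regular solutions with
these data agree for $t\ge t_0$ close to $t_0$.
\end{theorem}
\begin{proof}
We take $T_{\mathrm{loc}}\le1$. Constants $C$ may depend on $T_1$ and $A$.

\emph{Step 1: The coefficients.} Let $f$ satisfy $2m/r\le\frac12$ and
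$\|f\|_0\le2A$. The derivatives of order at most $n$ of $\rho,\mathbf j,S$ are
$O(\|f\|_n\jap x^{-N})$. Since $\bar m(x)=4\pi\int_0^1s^2\rho(sx)\,ds$, those of
$\bar m$ are $O(\|f\|_n\jap x^{-3})$. Moreover $h=2\bar m/(1+e^{-\lambda})$, and
$\nabla\mu=O(\jap x^{-2})$ is integrable along rays. We have
$\T=\partial_t+U_i\partial_{x_i}+F_iB_i$, where $U$ and $F$ are polynomials in
$\hat v$. By \eqref{e.field} and \eqref{e.UF}, the coefficients of these
polynomials and the functions $e^\mu$ and $m/r$ have two properties:
\begin{itemize}
\item for $n\ge1$, their $C^n(\R^3)$ norms are at most
$C(\|f\|_{n-1})(1+\|f\|_n)$;
\item in $C^0(\R^3)$, they are Lipschitz functions of $f$ for the norm
$\|\cdot\|_*$.
\end{itemize}

\emph{Step 2: The iteration.} Let $f_0(t)=\phi$. Given $f_q$, let $\T_q$ and
$\mu_q$ be determined by $f_q$, put $c_q=e^{\mu_q}\nu[f_q]\ge0$, and solve
\[
(\T_q+c_q)f_{q+1}=e^{\mu_q}Q^+(f_q,f_q),\qquad f_{q+1}(t_0)=\phi
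\]
along characteristics. Then $f_{q+1}$ is non-negative, spherically symmetric and
smooth in $(x,v)$. For $|I|=n$ we have $(\T_q+c_q)D^If_{q+1}=G_I$, where
\[
G_I=D^I\big(e^{\mu_q}Q^+(f_q,f_q)\big)+[c_q,D^I]f_{q+1}+[\T_q,D^I]f_{q+1}.
\]
By Lemma~\ref{l.Leibniz}, the first term is a combination of the
$Q^+(D^{I_1}f_q,D^{I_2}f_q)$ with $|I_1|+|I_2|\le n$. The second is a
combination of the $\nu[D^{I_1}f_q]D^{I_2}f_{q+1}$ with $|I_1|+|I_2|\le n$ and
$|I_2|\le n-1$. For these terms the hierarchy of weights absorbs the factor
$\jap v$ coming from $\nu$. The third is a combination of the $D^{I_2}f_{q+1}$
with $1\le|I_2|\le n$, whose coefficients contain at most $n+1-|I_2|$
derivatives of $U$ and $F$.

Suppose that $f_q$ satisfies $(A_{1/2})$ and $\|f_q\|_1\le2A$. Put
$y_n=\sum_{|I|\le n}(\jap v^{-|I|}W_0D^If_{q+1})^2$. By Proposition~\ref{p.Q}
and Step 1,
\[
\jap v^{-|I|}W_0|G_I|\le C\jap v^{\frac12}(1+y_1^{1/2})\qquad
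\text{for }|I|\le1.
\]
Lemma~\ref{l.transport} gives
$\T_q(\jap v^{-|I|}W_0D^If_{q+1})^2\le C(1+y_1)$. Integrating along each
characteristic, we get $\|f_{q+1}(t)\|_1^2\le A^2+C(t-t_0)$. The equation then
gives $\|\partial_tf_{q+1}\|_*\le C$, so $\|f_{q+1}(t)-\phi\|_*\le C(t-t_0)$. By
Step 1, $f_{q+1}$ satisfies $(A_{1/2})$ and $\|f_{q+1}\|_1\le2A$, provided
$T_{\mathrm{loc}}$ is small in terms of $T_1$ and $A$. These bounds therefore
hold for all $q$.

For $n\ge2$, each term of $G_I$ contains at most one factor of order $n$. If the
norms of order $n-1$ are bounded uniformly in $q$, the same argument gives
\[
\|f_{q+1}(t)\|_n^2\le C_n+C_n\int_{t_0}^t\|f_q(s)\|_n^2\,ds,
\]
where $C_n$ also depends on $\|\phi\|_n$. By induction, every norm is bounded
uniformly in $q$ on the same time interval.

\emph{Step 3: Convergence.} The difference of two iterates satisfies
\begin{multline*}
(\T_q+c_q)(f_{q+1}-f_q)=e^{\mu_q}Q^+(f_q,f_q)-e^{\mu_{q-1}}Q^+(f_{q-1},f_{q-1})\\
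-(\T_q-\T_{q-1}+c_q-c_{q-1})f_q.
\end{multline*}
By Step 1 and Proposition~\ref{p.Q}, the right side is bounded by
$C\|f_q-f_{q-1}\|_*\jap v^{3/2}/W_0$. Lemma~\ref{l.transport} with
$\mathcal W=W_0/\jap v$ yields
\[
\|(f_{q+1}-f_q)(t)\|_*^2\le C\int_{t_0}^t\|(f_q-f_{q-1})(s)\|_*^2\,ds.
\]
So $f_q$ converges in $\|\cdot\|_*$, uniformly in time. By interpolation, all
derivatives in $(x,v)$ converge locally uniformly. The limit $f$ solves the
reduced system and all its norms are bounded. Differentiating the equation in
time shows inductively that
$|\partial_t^nD^If|\le C_{n,I}\jap v^{n+|I|}/W_0$. Hence $f$ and the metric are
smooth, and $f$ is regular.

Finally, any regular solution with data $\phi$ has $\|\partial_tf\|_*$ locally
bounded, so it satisfies $(A_{1/2})$ near $t_0$. The difference estimate above
then gives uniqueness.
\end{proof}

\section{Bootstrap assumption and the bootstrap theorem}\label{s.boot}

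Our only bootstrap assumption is
\begin{equation}\label{e.boot}
\rho(t,x)\le\eta\,\frac{\tau^{N-3}}{(\tau+r)^N},\qquad\eta=\eps^{\frac34}.
\end{equation}

\begin{theorem}\label{t.boot}
There are $\eps_0,C_0>0$, depending only on $N,d_0,\sigma_0,b$, with
$C_0\eps_0\le\frac12\eps_0^{3/4}$ and with the following property. Let $\fin$ be
as in Theorem~\ref{t.global}. Let $f$ be a regular solution on $[0,\Tb)$ with
data $\fin$ which satisfies \eqref{e.boot}. Then on $[0,\Tb)$ the solution
satisfies $(A_{1/4})$, and \eqref{e.boot} holds with $\eta=C_0\eps$. If
$\Tb<\infty$, then $\sup_{t<\Tb}\|f(t)\|_1<\infty$.
\end{theorem}

In Sections~\ref{s.coef} and~\ref{s.weighted} the hypotheses of this theorem are
in force, and $\eps_0$ is decreased whenever necessary.

\section{Estimates for the coefficients}\label{s.coef}

\begin{lemma}\label{l.metric}
We have
\[
|\lambda|+|\mu|\lesssim\frac\eta{\tau+r},\qquad
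|\Gamma|+|F|\lesssim\frac\eta{(\tau+r)^2},\qquad
\rho+|\Riem|\lesssim\frac\eta{(\tau+r)^3}.
\]
In particular $(A_{1/4})$ holds.
\end{lemma}
\begin{proof}
Since $N>3$, \eqref{e.boot} gives $\rho\le\eta(\tau+r)^{-3}$ and
$m\lesssim\eta\min\{1,r^3\tau^{-3}\}$. So $\bar m\lesssim\eta(\tau+r)^{-3}$. The
bounds on $\lambda$, $\mu$, $\Gamma$ and $F$ now follow from \eqref{e.field},
\eqref{e.E3}, \eqref{e.Gamma} and \eqref{e.UF}. They imply $(A_{1/4})$ because
$\delta\le1$.

For $r>0$ the metric is a warped product of the round sphere and the metric
$\bar{\mathbf g}=-e^{2\mu}dt^2+e^{2\lambda}dr^2$. Let $\bar K$ be the Gauss
curvature of $\bar{\mathbf g}$. Rotate $(e_i)$ so that one vector is radial. In
this frame the non-zero components of $\Riem$ are, up to sign, $\bar K$, the
components of $r^{-1}\bar\nabla^2r$, and $r^{-2}(1-e^{-2\lambda})=2\bar m$. For
$a,a'$ in the $(t,r)$-plane and a unit vector $e$ tangent to the sphere,
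\[
\Ric(a,a')=\bar K\,\bar{\mathbf g}(a,a')-2r^{-1}\bar\nabla^2r(a,a'),\qquad
\Ric(e,e)=2\bar m-r^{-1}\operatorname{tr}_{\bar{\mathbf g}}\bar\nabla^2r.
\]
The second formula bounds the trace of $r^{-1}\bar\nabla^2r$. The trace of the
first then bounds $\bar K$, and the first itself bounds $r^{-1}\bar\nabla^2r$.
Hence $|\Riem|\lesssim|\Ric|+\bar m\lesssim\rho+\bar m$, by the Einstein
equations. The bound extends to $r=0$ by continuity.
\end{proof}

Let $(X(s),V(s))$ be the characteristic of $\T$ which equals $(x,v)$ at $s=t$.
We define
\[
Z(t,x,v):=X(0).
\]
Then $\T Z=0$. Since $|U|\le1$, we also have $|Z-x|\le t$.

\begin{proposition}\label{p.null}
For all $t<\Tb$ and $x\in\R^3$, the map $v\mapsto Z(t,x,v)$ is $t$-dispersive.
\end{proposition}
\begin{proof}
We may assume $t>0$. We regard $Z$ as a function of $\hat v$ in the open unit
ball. The ball is convex, so it suffices to prove that
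\begin{equation}\label{e.dZ}
|\zeta\cdot\nabla_{\hat v}Z+t\zeta|\lesssim\eta t
\qquad\text{for every unit vector }\zeta.
\end{equation}

\emph{Step 1: The Jacobi equation.} For small $\xi\in\R$, let
$\gamma(s,\xi)=(s,X(s))$ be the geodesic through $(t,x)$ with velocity
$\hat v+\xi\zeta$ there. Put $\ell=e_0+\hat V_ie_i$. Its components are bounded
by $1$, uniformly in $v$. We have $\partial_s\gamma=e^\mu\ell$. Since
$\jap V\ell$ is parallel along the geodesic, $\nabla_s\ell=\kappa\ell$ with
$\kappa=-\partial_s\log\jap V$, and $|\kappa|\le|F|$.

Let $J=\partial_\xi\gamma$ and $P=\nabla_\xi\ell$. Commuting covariant
derivatives, we find that modulo multiples of $\ell$,
\begin{equation}\label{e.Jacobi}
\nabla_sJ\equiv e^\mu P,\qquad
\nabla_sP\equiv\kappa P+e^\mu\,\Riem(\ell,J)\ell.
\end{equation}
The discarded terms contain $\partial_\xi\kappa$, which involves derivatives of
the matter that we do not control.

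Any vector field $a$ along $\gamma$ decomposes as $a=a^0\ell+(\pi a)_ie_i$,
where $(\pi a)_i=a^i-a^0\hat V_i$. Differentiating this and using
$\nabla_s\ell=\kappa\ell$ gives
\[
|\partial_s(\pi a)-\pi(\nabla_sa)|\lesssim|\Gamma|\,|\pi a|.
\]
Put $\mathbf J=\pi J$ and $\mathbf P=\pi P$ at $\xi=0$. The field $J$ is tangent
to the slices of constant time, so $J=\mathbf J_ie_i$. By \eqref{e.Jacobi} and
Lemma~\ref{l.metric},
\[
|\partial_s\mathbf J-\mathbf P|\lesssim\eta|\mathbf P|
+\frac{\eta|\mathbf J|}{(1+s)^2},\qquad
|\partial_s\mathbf P|\lesssim\frac{\eta|\mathbf P|}{(1+s)^2}
+\frac{\eta|\mathbf J|}{(1+s)^3}.
\]
At $s=t$ we have $\mathbf J=0$ and $\mathbf P=\zeta$.

\emph{Step 2: Integration.} Let $\psi(s)=1+(t-s)(1+s)^{-2}$. Note that
$\int_s^t\psi\le2(t-s)$. The quantity
\[
\mathcal M=\sup_{0\le s<t}\max\Big\{\frac{|\mathbf J(s)|}{t-s},
\frac{|\mathbf P(s)|}{\psi(s)}\Big\}
\]
is finite. The second inequality of Step 1 gives
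$|\partial_s\mathbf P|\lesssim\eta\mathcal M\big((1+s)^{-2}+(t-s)(1+s)^{-3}\big)$.
Hence $|\mathbf P-\zeta|\lesssim\eta\mathcal M\psi$. The first inequality then
gives $|\partial_s\mathbf J-\zeta|\lesssim\eta\mathcal M\psi$, and so
\[
|\mathbf J(s)+(t-s)\zeta|\lesssim\eta\mathcal M\,(t-s).
\]
It follows that $\mathcal M\le1+C\eta\mathcal M$, and thus $\mathcal M\le2$.
Finally,
$\zeta\cdot\nabla_{\hat v}Z=(I-h\,X\otimes X)\mathbf J$ at $s=0$, and
$h|X|^2\lesssim\eta$. This proves \eqref{e.dZ}.
\end{proof}

\section{Weighted estimates}\label{s.weighted}

The global weight is
\[
W(t,x,v)=\jap{Z(t,x,v)}^N\jap v^{4N}e^{d(t)\jap v}.
\]
Since $|Z-x|\le t$, we have $\tau^{-N}W_0\le W\le\tau^NW_0$.

\begin{proposition}\label{p.zero}
On $[0,\Tb)$ we have $Wf\le2\eps$.
\end{proposition}
\begin{proof}
The function $E(t)=\sup_{x,v}Wf$ is locally bounded because $f$ is regular. By
\eqref{e.data}, $E(0)\le\eps$. Using $\T Z=0$ and $|F|\lesssim\eta\tau^{-2}$, we
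get
\[
\T\log W\le-|\dot d|\jap v+(4N+2d_0\jap v)|F|\le-\tfrac12|\dot d|\jap v.
\]
By Propositions~\ref{p.null} and~\ref{p.Q},
\[
We^\mu Q^+(f,f)\lesssim E^2\tau^{-1-\delta}\jap v^{\frac12}.
\]
We apply Lemma~\ref{l.transport} with $C_1=0$ and $c=e^\mu\nu[f]$, and integrate
along characteristics. Since $|\dot d|=\delta d_0\tau^{-1-\delta}$,
\[
E(t)^2\le\eps^2+C\int_0^t(1+s)^{-1-\delta}E(s)^4\,ds.
\]
The right side is continuous in $t$. As long as it is at most $4\eps^2$, it is
at most $\eps^2+16C\delta^{-1}\eps^4\le2\eps^2$. So it never reaches $4\eps^2$.
\end{proof}

\begin{proposition}\label{p.first}
If $\Tb<\infty$, then $\|f(t)\|_1$ is bounded on $[0,\Tb)$.
\end{proposition}
\begin{proof}
Constants $C$ may now depend on $\Tb$. Proposition~\ref{p.zero} gives
$\|f\|_0\le C$. Let $Y$ range over the six fields $H_i,B_i$, and put
$E_1(t)=\max_Y\|Yf(t)\|_*$. By Lemma~\ref{l.metric}, the families $\{H_i,B_i\}$
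and $\{\partial_{x_i},B_i\}$ are linear combinations of each other with bounded
coefficients. So $E_1$ is locally bounded, and it suffices to bound it on all of
$[0,\Tb)$.

Let $\mathcal L=v^\alpha H_\alpha$. Then
\[
[\mathcal L,Y]=v^\alpha[H_\alpha,Y]-(Yv^\alpha)H_\alpha,\qquad
|Yv^\alpha|\lesssim\jap v.
\]
Since the connection is metric, $H_\alpha-e_\alpha$ is a Lorentz generator with
coefficients $O(|\Gamma|)$. The same is therefore true of $[H_\alpha,B_i]$. For
two horizontal fields, the definition of curvature gives
\[
[H_\alpha,H_\beta]=(\Gamma^\gamma_{\alpha\beta}-\Gamma^\gamma_{\beta\alpha})
H_\gamma-\big(\Riem(e_\alpha,e_\beta)e_\gamma\big)^i\,
\frac{v^\gamma}{\jap v}B_i.
\]
Also $H_0f=Q(f,f)-\hat v_iH_if$ by \eqref{e.EB}. Since $\Gamma$ and $\Riem$ are
bounded,
\[
\jap v^{-1}|[\mathcal L,Y]f|\lesssim\sum_{\tilde Y}|\tilde Yf|+|Q(f,f)|
\le C(1+E_1)\frac{\jap v}{W_0}.
\]

By Lemma~\ref{l.Leibniz}, each $Y$ obeys the Leibniz rule with $\jap vQ$.
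Applying $Y$ to \eqref{e.EB} therefore gives
\[
(\T+e^\mu\nu[f])Yf=e^\mu\Big(Q^+(Yf,f)+Q^+(f,Yf)-f\,\nu[Yf]
+\jap v^{-1}[\mathcal L,Y]f\Big).
\]
By Proposition~\ref{p.Q}, the right side is bounded by
$C(1+E_1)\jap v^{3/2}/W_0$. Lemma~\ref{l.transport} with $\mathcal W=W_0/\jap v$
yields
\[
E_1(t)^2\le E_1(0)^2+C\int_0^t\big(1+E_1(s)^2\big)\,ds,
\]
and Gr\"onwall's inequality concludes the proof.
\end{proof}

\subsection{Putting things together}

\begin{proof}[Proof of Theorem~\ref{t.boot}]
In view of Lemma~\ref{l.metric} and Proposition~\ref{p.first}, it remains to
improve \eqref{e.boot}. By Proposition~\ref{p.zero},
\[
\rho(t,x)\le2\eps\int\jap{Z(t,x,v)}^{-N}e^{-d_0\jap v}\,dv.
\]
For $r\le2\tau$, Proposition~\ref{p.null} and \eqref{e.vol} give
$\rho\lesssim\eps\tau^{-3}$. For $r\ge2\tau$ we have $|Z|\ge r-t\ge r/2$, so
$\rho\lesssim\eps r^{-N}$. In both cases
$\rho\le C_0\eps\tau^{N-3}(\tau+r)^{-N}$, with $C_0$ depending only on
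$N,d_0,\sigma_0,b$. Finally we decrease $\eps_0$ so that
$C_0\eps_0\le\frac12\eps_0^{3/4}$.
\end{proof}

\section{Proof of Theorem \ref{t.global}}\label{s.proof}

\begin{proof}[Proof of Theorem~\ref{t.global}]
\emph{Existence and uniqueness.} By \eqref{e.data},
$\rho(0,x)\lesssim\eps\jap x^{-N}$. So $\fin$ satisfies $(A_{1/4})$, and it
satisfies \eqref{e.boot} with $\eta/2$ in place of $\eta$. All the norms
$\|\fin\|_n$ are finite. For a regular solution, $\jap x^N\rho_t$ is bounded
locally in time, so the best constant in \eqref{e.boot} at time $t$ is
continuous in $t$.

Let $T_{\max}$ be the supremum of the times $T$ for which there is a regular
solution on $[0,T]$ with data $\fin$ satisfying \eqref{e.boot}. By
Theorem~\ref{t.local}, $T_{\max}>0$. Such a solution satisfies $(A_{1/4})$ at
all times. By the uniqueness in Theorem~\ref{t.local}, it agrees with every
other regular solution with the same data on their common interval. We thus
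have one solution on $[0,T_{\max})$.

Suppose that $T_{\max}<\infty$. By Theorem~\ref{t.boot}, $\|f(t)\|_1$ is
bounded. So Theorem~\ref{t.local} applies at every $t_0<T_{\max}$ with the same
$T_{\mathrm{loc}}$, and the solution extends past $T_{\max}$. Up to $T_{\max}$
it satisfies \eqref{e.boot} with the constant $C_0\eps\le\frac12\eps^{3/4}$. By
continuity, \eqref{e.boot} holds slightly beyond $T_{\max}$. This is a
contradiction, so $T_{\max}=\infty$.

\emph{Proof of (i).} This is Lemma~\ref{l.metric} with $\eta=C_0\eps$.

\emph{Proof of (ii).} Let $P^\alpha e_\alpha$ be the tangent of a future
directed causal geodesic with affine parameter $\varsigma$. Then
$|P^\alpha|\le P^0$ and $dt/d\varsigma=e^{-\mu}P^0$. The geodesic equation gives
\begin{equation}\label{e.energy}
\Big|\frac{dx}{dt}\Big|\le1,\qquad
\Big|\frac{dP^\alpha}{dt}\Big|\lesssim|\Gamma|P^0\lesssim\eps\tau^{-2}P^0.
\end{equation}
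So the geodesic exists for all $t$, and $P^0$ stays within a factor $2$ of its
initial value. Hence $d\varsigma/dt$ is bounded below, and $\varsigma\to\infty$.

\emph{Proof of (iii).} By \eqref{e.energy}, $V(t)$ converges and
$\frac12\jap v\le\jap{V(t)}\le2\jap v$. Since $U=\hat v+O(\eps/\tau)$, we also
have $X(t)/t\to\hat V_\infty$. Along this geodesic $Z=x$. So
Propositions~\ref{p.zero} and~\ref{p.Q} give, for
$f^\sharp(t)=f(t,X(t),V(t))$,
\[
f^\sharp\le2\eps\jap x^{-N}e^{-d_0\jap v/2},\qquad
|\partial_tf^\sharp|\lesssim\eps^2\tau^{-1-\delta}\jap x^{-N}e^{-d_0\jap v/2}.
\]
Thus $f_\infty$ exists. By the invariance of $e^\lambda dx\,dv$,
\[
m(t,t\xi)=\iint_{\{|X(t)|\le t\xi\}}e^{-\lambda(t,X(t))}\jap{V(t)}f^\sharp(t)\,
e^{\lambda(0,x)}\,dx\,dv.
\]
By dominated convergence, $m(t,t\xi)\to m_\infty(\xi)$ at every point of
continuity of the monotone function $m_\infty$. The same argument without the
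restriction on $X(t)$ gives $M=m_\infty(1)$, because $|\hat V_\infty|<1$.

By (i), $\partial_\xi\big(m(t,t\xi)\big)=4\pi t^3\xi^2\rho\lesssim\eps$. So
$m_\infty$ is Lipschitz, and the convergence is uniform on $[0,1]$. For
$\xi\ge1$ we have $m(t,t)\le m(t,t\xi)\le M=m_\infty(\xi)$, so it is uniform
there as well.
\end{proof}

\begin{thebibliography}{99}

\bibitem{And} H.~Andr\'easson. The Einstein--Vlasov system/kinetic theory.
\emph{Living Rev. Relativ.}, 14:4, 2011.

\bibitem{BCB} D.~Bancel and Y.~Choquet-Bruhat. Existence, uniqueness, and local
stability for the Einstein--Maxwell--Boltzmann system. \emph{Comm. Math. Phys.},
33:83--96, 1973.

\bibitem{BD} C.~Bardos and P.~Degond. Global existence for the Vlasov--Poisson
equation in 3 space variables with small initial data. \emph{Ann. Inst. H.
Poincar\'e Anal. Non Lin\'eaire}, 2(2):101--118, 1985.

\bibitem{BT} N.~Bellomo and G.~Toscani. On the Cauchy problem for the nonlinear
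Boltzmann equation: global existence, uniqueness and asymptotic stability.
\emph{J. Math. Phys.}, 26(2):334--338, 1985.

\bibitem{CL} C.~Cao and X.~Li. Global stability of vacuum for the relativistic
Vlasov--Maxwell--Boltzmann system. arXiv:2601.04018, 2026.

\bibitem{CK} C.~Cercignani and G.~M. Kremer. \emph{The Relativistic Boltzmann
Equation: Theory and Applications}. Birkh\"auser, Basel, 2002.

\bibitem{Cha} S.~Chaturvedi. Stability of vacuum for the Landau equation with
hard potentials. \emph{Probab. Math. Phys.}, 3(4):791--838, 2022.

\bibitem{ChL} S.~Chaturvedi and J.~Luk. Linear stability of traveling
Maxwellians for Landau equation with very soft potentials. arXiv:2608.18407,
2026.

\bibitem{FJS} D.~Fajman, J.~Joudioux, and J.~Smulevici. The stability of the
Minkowski space for the Einstein--Vlasov system. \emph{Anal. PDE},
14(2):425--531, 2021.

\bibitem{Gl} R.~T. Glassey. Global solutions to the Cauchy problem for the
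relativistic Boltzmann equation with near-vacuum data. \emph{Comm. Math. Phys.},
264:705--724, 2006.

\bibitem{GS} R.~T. Glassey and W.~A. Strauss. Asymptotic stability of the
relativistic Maxwellian. \emph{Publ. Res. Inst. Math. Sci.}, 29:301--347, 1993.

\bibitem{HST} C.~Henderson, S.~Snelson, and A.~Tarfulea. Local existence, lower
mass bounds, and a new continuation criterion for the Landau equation. \emph{J.
Differential Equations}, 266:1536--1577, 2019.

\bibitem{HLPZ} X.~Hu, S.~Liu, H.~Peng, and Y.~Zhou. Relativistic collision
geometry and global near-vacuum solutions at critical transverse regularity.
arXiv:2610.40322, 2026.

\bibitem{IS} R.~Illner and M.~Shinbrot. The Boltzmann equation: global existence
for a rare gas in an infinite vacuum. \emph{Comm. Math. Phys.}, 95(2):217--226,
1984.

\bibitem{LN} H.~Lee and E.~Nungesser. Future global existence and asymptotic
behaviour of solutions to the Einstein--Boltzmann system with Bianchi I
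symmetry. \emph{J. Differential Equations}, 262:5425--5467, 2017.

\bibitem{LR} H.~Lee and A.~D. Rendall. The Einstein--Boltzmann system and
positivity. \emph{J. Hyperbolic Differ. Equ.}, 10:77--104, 2013.

\bibitem{Li} X.~Li. Leafwise thermalization near vacuum for the inhomogeneous
Landau equation with very soft and Coulomb potentials. arXiv:2611.18962, 2026.

\bibitem{LT} H.~Lindblad and M.~Taylor. Global stability of Minkowski space for
the Einstein--Vlasov system in the harmonic gauge. \emph{Arch. Ration. Mech.
Anal.}, 235:517--633, 2020.

\bibitem{Luk} J.~Luk. Stability of vacuum for the Landau equation with
moderately soft potentials. \emph{Ann. PDE}, 5:11, 2019.

\bibitem{NT} N.~Noutchegueme and E.~Takou. Global existence of solutions for the
Einstein--Boltzmann system with cosmological constant in the Robertson--Walker
space-time. \emph{Commun. Math. Sci.}, 4:291--314, 2006.

\bibitem{RR} G.~Rein and A.~D. Rendall. Global existence of solutions of the
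spherically symmetric Vlasov--Einstein system with small initial data.
\emph{Comm. Math. Phys.}, 150:561--583, 1992. Erratum: 176:475--478, 1996.

\bibitem{St} R.~M. Strain. Global Newtonian limit for the relativistic Boltzmann
equation near vacuum. \emph{SIAM J. Math. Anal.}, 42:1568--1601, 2010.

\bibitem{TC} E.~Takou and F.~L. Ciake Ciake. The relativistic Boltzmann equation
on a spherically symmetric gravitational field. \emph{Classical Quantum
Gravity}, 34:195006, 2017.

\end{thebibliography}
\end{document}
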